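\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{N-1}}
\newcommand{\Wo}{W_0^{1,p}(\Omega)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Non-Ljusternik--Schnirelman eigenvalues of the $p$-Laplacian exist for all $p\neq2$, and the spectrum need not be discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace*{-8ex}

\begin{abstract}
Bobkov recently showed that the Ljusternik--Schnirelman (LS) sequence misses an eigenvalue of the Dirichlet $p$-Laplacian in certain planar rectangles when $p>2$ is close to $2$. We remove the restrictions on the exponent and the dimension. For every $p\neq2$ and $N\geq2$, there are smooth convex domains in $\R^N$, arbitrarily close to a ball, with arbitrarily many non-LS eigenvalues, and there is a bounded domain with infinitely many. We also answer negatively the question of whether the spectrum of a bounded domain is always discrete: for $N\geq3$ and $1<p<2$, the spectrum of the ball has infinitely many accumulation points.
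\end{abstract}

\section{Introduction}

Let $N\geq2$, let $1<p<+\infty$, and let $\Omega\subset\R^N$ be a bounded domain. By the \textit{spectrum} of $\Omega$ we mean the set of \textit{eigenvalues} $\lambda$ for which the problem
\begin{equation}\tag{$\mathcal D$}
-\Delta_pu:=-\dv(|\nabla u|^{p-2}\nabla u)=\lambda|u|^{p-2}u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
has a weak solution $u\in\Wo\setminus\{0\}$. Equivalently, it is the set of critical values of $R[u]=\|\nabla u\|_p^p/\|u\|_p^p$. The Ljusternik--Schnirelman method produces the eigenvalues
\begin{equation}\label{eq:LS}
\lambda_k(\Omega)=\inf\Big\{\max_{\mathcal A}R:\ \mathcal A=-\mathcal A\subset\Wo\setminus\{0\}\text{ is compact},\ \operatorname{ind}\mathcal A\geq k\Big\},\quad k\in\mathbb N,
\end{equation}
which tend to $+\infty$. Here $\operatorname{ind}$ is the Krasnoselskii genus, the cohomological index, or the cogenus; see \cite{bob2,PAO}. We call an eigenvalue \textit{non-LS} if it belongs to none of these three sequences.

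If $p=2$, or in dimension one, \eqref{eq:LS} lists the whole spectrum. In the remaining cases, two questions go back to \cite{F,FNSS}; see \cite{bob1} for their history.
\begin{enumerate}[label={($\mathcal P_\arabic*$)}]
\item\label{P1} For which $p$ and $N$ do non-LS eigenvalues exist?
\item\label{P2} Is the spectrum of a bounded domain discrete?
\end{enumerate}
The closest earlier results are the following.
\begin{enumerate}
\item \textsc{Binding \& Rynne} \cite{BR} obtained any prescribed finite number of non-LS eigenvalues for each $p\neq2$, for periodic and Neumann problems with a suitable weight or potential. \textsc{Dr\'abek \& Tak\'a\v{c}} \cite{DT} gave a minimax description of such an eigenvalue in the periodic case.
\item \textsc{Brasco \& Franzina} \cite{BF} found a nondiscrete spectrum for the energy $\|\nabla u\|_p^p$ on an $L^q$-sphere with $q<p$, in a disconnected set.
\item \textsc{Bobkov} \cite{bob1} gave the first example for $(\mathcal D)$ itself: if $N=2$ and $p>2$ is close enough to $2$, then rectangles close to the square have a non-LS eigenvalue. The proof compares branches of eigenvalues issuing from $p=2$ and uses the numerical values of two integrals.
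\end{enumerate}
We know of no result on \ref{P1} for $(\mathcal D)$ outside the range of \cite{bob1}, and of no answer to \ref{P2}. Our first theorem covers the whole range in \ref{P1}.

\begin{theorem}\label{thm:main}
Let $N\geq2$ and $p\in(1,+\infty)\setminus\{2\}$.
\begin{enumerate}[label={\rm(\roman*)}]
\item For every $n\in\mathbb N$, every $C^\infty$-neighborhood of the unit ball contains a smooth strictly convex domain with at least $n$ distinct non-LS eigenvalues.
\item There is a bounded domain in $\R^N$ with infinitely many distinct non-LS eigenvalues.
\end{enumerate}
\end{theorem}

The second theorem answers \ref{P2}. We write $(r,\theta)$ for polar coordinates in the $(x_1,x_2)$-plane.

\begin{theorem}\label{thm:acc}
Let $N\geq3$ and $1<p<2$, and let $m\in\mathbb N$ satisfy
\begin{equation}\label{eq:m}
m^2>2+\frac{4(p-1)}{(2-p)^2}.
\end{equation}
Let $\Omega$ be a bounded convex domain, symmetric with respect to each of the hyperplanes containing $\{\theta=j\pi/m\}$, $j\in\mathbb Z$. Then the first eigenvalue $\lambda_*$ of the sector $S=\Omega\cap\{0<\theta<\pi/m\}$ is the limit of a strictly increasing sequence of eigenvalues of $\Omega$.
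\end{theorem}

\begin{corollary}\label{cor:ball}
Let $N\geq3$. For every $p\in(1,2)$, the spectrum of the ball has infinitely many accumulation points. The spectrum of the cube is not discrete if $p<(15-\sqrt{15})/7=1.589\ldots$, and that of any rectangular box or ellipsoid is not discrete if $p<3-\sqrt3$. In all these cases, a bounded interval contains infinitely many non-LS eigenvalues.
\end{corollary}

For Theorem~\ref{thm:main}, we minimize $R$ among odd functions in a ball. The minimizers form a sphere, and a perturbation of the domain splits it into many local minima. The idea of breaking up a continuum of eigenfunctions is taken from \cite{BR}. To realize it by changing only the domain, we prove that the $p$-th power of the normal derivative of a minimizer contains infinitely many spherical harmonics when $p\neq2$. For Theorem~\ref{thm:acc}, we observe that a sector eigenfunction vanishes so fast on the axis $\{r=0\}$ that $R$ decreases in infinitely many independent directions, and we conclude as in \textsc{Clark}'s theorem \cite{clark}. No numerical computation is involved.

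Section~\ref{sec:prelim} contains the auxiliary statements for Theorem~\ref{thm:main}, which is proved and discussed in Section~\ref{sec:proof}. Section~\ref{sec:ball} is devoted to Theorem~\ref{thm:acc}; from the preceding sections it needs only Section~\ref{sec:general}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General facts}\label{sec:general}

Functions from $\Wo$ are extended by zero, $B_\rho=\{|x|<\rho\}$, and $c,C$ are positive constants. For a centrally symmetric open set $\Omega$, we put
$$
X(\Omega)=\{u\in\Wo:\ u(-x)=-u(x)\}.
$$
We freely use the boundedness of eigenfunctions, their $C^{1,\gamma}$-regularity in the interior and up to smooth parts of the boundary \cite{lieberman}, Harnack's inequality \cite{trudinger}, and Hopf's lemma \cite{vazquez}. In a domain, the first eigenvalue is simple and is the only one with a positive eigenfunction \cite{KL}.

Let $\mathcal N(\Lambda)<+\infty$ be the number of genus eigenvalues of $B_2$ not exceeding $\Lambda$.

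\begin{lemma}\label{lem:count}
If $\Omega\subset B_2$ has $3\mathcal N(\Lambda)+n$ distinct eigenvalues in $(0,\Lambda]$, then at least $n$ of them are non-LS.
\end{lemma}
\begin{proof}
The genus is the largest of the three indices \cite{PAO}, and \eqref{eq:LS} is monotone with respect to the domain. So each of the three sequences has at most $\mathcal N(\Lambda)$ terms in $(0,\Lambda]$.
\end{proof}

Let $Y$ be either $X(\Omega)$, or the subspace of $\Wo$ of functions invariant under a finite group of rotations of $\Omega$. Averaging test functions over the group shows that critical points of $R|_Y$ are eigenfunctions.

\begin{lemma}\label{lem:deform}
Let $T$ be a linear involution of $Y$ preserving $\|u\|_p$ and $\|\nabla u\|_p$. If $[a,b]\subset(0,+\infty)$ contains no eigenvalue, then there is a homotopy $\eta_t$, $t\in[0,1]$, of $Y\setminus\{0\}$ commuting with $T$ such that $\eta_0=\mathrm{id}$, $R[\eta_t(u)]\leq R[u]$, and $R[\eta_1(u)]\leq a$ whenever $R[u]\leq b$.
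\end{lemma}
\begin{proof}
The functional $I(u)=\frac12\|\nabla u\|_p^{2p}-\|u\|_p^p$ is $C^1$ on $Y$ and satisfies the Palais--Smale condition. Its nonzero critical points are eigenfunctions, with $I=-1/(2\lambda^2)$, and $\min_{s>0}I(su)=-1/(2R[u]^2)$. Move $u$ along its ray to this minimum, and then apply the classical deformation lemma \cite[Chapter~II]{struwe} to $I$, with a pseudo-gradient field averaged over $\{\mathrm{id},T\}$.
\end{proof}

\subsection{Odd minimizers in radial domains}

In what follows, $\Omega_0$ is either $B_1$ or the shell $B_1\setminus\overline{B_{1/2}}$, and $\mu$ is the minimum of $R$ over $X(\Omega_0)\setminus\{0\}$. For $e\in\Sph$, let $u_e$ be the odd extension of the positive first eigenfunction of $\Omega_0\cap\{\langle x,e\rangle>0\}$, with $\|u_e\|_p=1$. By simplicity, $u_e$ is axially symmetric about $e$. The next proof combines polarization with regularity, in the spirit of \cite{BWW}.

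\begin{lemma}\label{lem:unique}
The normalized minimizers of $R$ in $X(\Omega_0)$ are exactly the functions $u_e$, $e\in\Sph$.
\end{lemma}
\begin{proof}
Let $u$ be a minimizer. For $v\neq0$, let $\sigma_v$ be the reflection across $v^\perp$. The polarization of $u$, equal to $\max\{u,u\circ\sigma_v\}$ in $\{\langle x,v\rangle>0\}$ and to $\min\{u,u\circ\sigma_v\}$ elsewhere, is odd and has the same norms $\|u\|_p$ and $\|\nabla u\|_p$. It is therefore a minimizer, and hence of class $C^1$. Consequently,
\begin{equation}\label{eq:pol}
|x|=|y|,\quad x\neq y,\quad u(x)=u(y)\qquad\Longrightarrow\qquad\nabla u(y)=\sigma_{x-y}\nabla u(x).
\end{equation}
Since $\nabla u$ is even, the choice $y=-x$ gives $\nabla u(x)\perp x$ at every zero $x\neq0$ of $u$.

Let $F=\{u\leq0\}$, a closed subset of $\Omega_0\setminus\{0\}$. If an open ball contained in $\{u>0\}$ touches $F$ at $x$, then, by Hopf's lemma, $\nabla u(x)$ is a nonzero normal to this ball. Thus the radial vector field is tangent to all such balls. Bony's theorem \cite[Th\'eor\`eme~2.1]{bony} says that a closed set is invariant under the flow of a Lipschitz field with this property. The same applies to $-F$, so the sign of $u$ is constant on each radial segment.

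Take one such touching point $x$, and put $v=\nabla u(x)=\nabla u(-x)\neq0$. If $y\neq\pm x$ is a zero of $u$ with $|y|=|x|$, then \eqref{eq:pol} gives $\sigma_{x-y}v=\sigma_{x+y}v$. As $x-y\perp x+y$, the vector $v$ is orthogonal to both, and so $y\perp v$. Hence, on this sphere, $u$ has constant and opposite signs in the two hemispheres bounded by $v^\perp$. It follows that $\{u>0\}$ is a half of $\Omega_0$, and $u$ is a multiple of some $u_e$. By rotation, every $u_e$ is a minimizer.
\end{proof}

\subsection{The boundary flux is not a polynomial}

On the unit sphere we have
$$
|\nabla u_e(\omega)|^p=K(\langle\omega,e\rangle),
$$
where $K\in C[-1,1]$ is even, $K(0)=0$, and $K(s)>0$ for $s\neq0$. If $p=2$, then $K(s)=cs^2$. The following fact is the only place in the proof of Theorem~\ref{thm:main} where $p\neq2$ matters. We use the hodograph method, as in \cite{IM}.

\begin{proposition}\label{prop:flux}
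If $p\neq2$, then $K$ is not a polynomial.
\end{proposition}
\begin{proof}
Suppose it is. Take $e=e_N$ and regard $u=u_e$ as a function of $z=(z_1,z_2)$, where $x_N/|x|=\sin z_1$ and $|x|=e^{-z_2}$. Near the vertex of the quadrant $Q=(0,+\infty)^2$, the function $u$ is positive in $Q$, vanishes on $\partial Q$, and solves
\begin{equation}\label{eq:planar}
\dv\big(e^{(p-N)z_2}\cos^{N-2}z_1\,|\nabla u|^{p-2}\nabla u\big)+\mu e^{-Nz_2}\cos^{N-2}z_1\,u^{p-1}=0.
\end{equation}
Since $K$ is an even polynomial vanishing at $0$, there are $j\in\mathbb N$ and $c_0>0$ such that
\begin{equation}\label{eq:data}
\partial_2u(z_1,0)=c_0z_1^{\alpha-1}\big(1+O(z_1^2)\big),\qquad\alpha=1+2j/p.
\end{equation}

\textit{Step 1: blow-up.} The functions $u_\rho(z)=\rho^{-\alpha}u(\rho z)$ solve equations whose coefficients tend smoothly to those of $\Delta_pU=0$ as $\rho\to0$. Harnack's inequality and the Hopf barrier in a disk tangent to $\partial Q$ at $(1,0)$ give $u_\rho(1,1)\leq C\partial_2u_\rho(1,0)\leq C$. By Harnack chains, $u_\rho\leq C\dist(z,\partial Q)^{-C}$ on bounded subsets of $Q$, so a small positive power of $u_\rho$ is locally bounded in $L^1$. The zero extension of $u_\rho$ is a subsolution, and the local maximum estimate \cite{trudinger}, which holds with any positive exponent, bounds $u_\rho$ locally uniformly. Thus $\{u_\rho\}$ is precompact in $C^1_{\rm loc}(\overline Q\setminus\{0\})$.

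Any limit $U$ is positive and $p$-harmonic in $Q$, vanishes on the sides, and satisfies $\partial_2U(z_1,0)=c_0z_1^{\alpha-1}$. After odd reflection, $U$ is analytic near the side $\{z_2=0\}$, where its gradient does not vanish, so it is determined there by these Cauchy data. A nonconstant planar $p$-harmonic function is analytic outside a discrete set \cite{manfredi}. Hence $U$ is unique. Therefore $u_\rho\to U$, and $U$ is homogeneous of degree $\alpha$. By Euler's identity and Hopf's lemma, $\nabla U\neq0$ in $\overline Q\setminus\{0\}$. The Schauder estimates now give convergence in $C^2_{\rm loc}(\overline Q\setminus\{0\})$.

Let $n$ and $\tau$ be unit vectors parallel and orthogonal to $\nabla u$. Since $u\leq C|z||\nabla u|$ near the vertex, \eqref{eq:planar} becomes
\begin{equation}\label{eq:nondiv}
(p-1)u_{nn}+u_{\tau\tau}=f,\qquad f=(N-p)\partial_2u+o(|\nabla u|)\quad\text{as }z\to0.
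\end{equation}

\textit{Step 2: Legendre transform.} We have $D^2U\,z=(\alpha-1)\nabla U\neq0$, so the equation for $U$ forces $\det D^2U<0$. The argument of $\nabla U$ is thus strictly monotone in the polar angle. As $\langle z,\nabla U\rangle>0$ in $Q$, it runs from $\pi/2$ to $0$. Hence $\nabla U$ is a diffeomorphism of $\overline Q\setminus\{0\}$ which interchanges the sides. The map $\nabla u$ also interchanges the sides, and in logarithmic polar coordinates it is $C^1$-asymptotic to $\nabla U$. So it is a diffeomorphism between punctured neighborhoods of the vertex in $\overline Q$. Put
$$
\xi=\nabla u(z)=q(\cos\vartheta,\sin\vartheta),\qquad\Phi(\xi)=\langle z,\xi\rangle-u(z).
$$
Then $\nabla\Phi=z$, $D^2\Phi=(D^2u)^{-1}$, $\Phi=0$ for $\vartheta\in\{0,\pi/2\}$, and \eqref{eq:nondiv} reads
\begin{equation}\label{eq:hodo}
\mathcal L\Phi:=(q\partial_q)^2\Phi+(p-2)q\partial_q\Phi+(p-1)\Phi_{\vartheta\vartheta}=q^2f\det D^2\Phi.
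\end{equation}
The Legendre transform $\Phi_0$ of $U$ is positive in $Q$, vanishes on the sides, is homogeneous of degree $b=\alpha/(\alpha-1)=1+p/(2j)$, and solves $\mathcal L\Phi_0=0$. Therefore
\begin{equation}\label{eq:b}
\Phi_0=c_1q^b\sin2\vartheta,\quad c_1>0,\qquad b^2+(p-2)b=4(p-1).
\end{equation}
In particular, $p-1=b(b-1)/(4-b)$, so that $1<b<4$ and $b\neq2$. By Step 1, $D^k(\Phi-\Phi_0)=o(q^{b-k})$ for $k\leq2$.

Substituting $b=1+p/(2j)$ in \eqref{eq:b}, we get
$$
p+1+\frac1{p-1}=6j-3+\frac3{2j+1}.
$$
For $j=1$ this means $p=2$, so $j\geq2$. If $p\geq3$ were an integer, comparing integer and fractional parts would give $p=6j-4$ and $3(p-1)=2j+1$, that is, $j=1$. Consequently, $p\neq N$.

\textit{Step 3: the second term of $\Phi$.} Set $d=2b-1$. Computing $\det D^2\Phi_0$, we obtain from \eqref{eq:nondiv} and \eqref{eq:hodo} that
$$
\mathcal L\Phi=q^d\big(c_2F(\vartheta)+o(1)\big),\qquad F(\vartheta)=\sin\vartheta\,(a\sin^22\vartheta+4\cos^22\vartheta),
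$$
where $c_2=(p-N)c_1^2(b-1)^2\neq0$ and $a=b^2/(p-1)=b(4-b)/(b-1)$. Define $\kappa>0$ by
$$
\kappa^2=\frac{d^2+(p-2)d}{p-1}=17-2b-\frac8b\in(7,9).
$$
As $\kappa$ is not an even integer, the problem
$$
(p-1)(g''+\kappa^2g)=c_2F,\qquad g(0)=g(\pi/2)=0,
$$
has a solution. The function $\Psi=\Phi-\Phi_0-q^dg(\vartheta)$ satisfies $\Psi=o(q^b)$ and $\mathcal L\Psi=o(q^d)$. We claim that
\begin{equation}\label{eq:Psi}
|\Psi|+|\Psi_\vartheta|=o(q^d).
\end{equation}
In the variable $t=-\log q$, we have $\mathcal L=\partial_t^2-(p-2)\partial_t+(p-1)\partial_\vartheta^2$. The coefficient $\psi$ of $\sin2\vartheta$ in the sine series of $\Psi$ solves $\psi''-(p-2)\psi'-4(p-1)\psi=o(e^{-dt})$. The homogeneous solutions are $e^{-bt}$ and a growing exponential. Since $d>b$ and $\psi=o(e^{-bt})$, variation of constants gives $\psi=o(e^{-dt})$. The $L^2(0,\pi/2)$-norm $y(t)$ of the rest of the series tends to zero and satisfies
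$$
y''-(p-2)y'-16(p-1)y\geq-o(e^{-dt})\quad\text{where }y>0.
$$
Since $\kappa<4$, the function $e^{-dt}$ is a strict supersolution, and the decaying homogeneous solution is $o(e^{-dt})$. By the maximum principle, $y=o(e^{-dt})$. Local $W^{2,s}$-estimates up to the sides, with $s>2$, yield \eqref{eq:Psi}.

On the side $z_2=0$ we have $\vartheta=\pi/2$ and, by \eqref{eq:Psi},
$$
z_1=-\Phi_\vartheta/q=2c_1q^{b-1}-\big(g'(\pi/2)+o(1)\big)q^{2b-2}.
$$
On the other hand, \eqref{eq:data} gives $z_1=(q/c_0)^{b-1}+O(q^{3b-3})$. Hence $g'(\pi/2)=0$. Multiplying the equation for $g$ by $\sin\kappa\vartheta$ and integrating, we find that $\int_0^{\pi/2}F\sin\kappa\vartheta\,d\vartheta=0$.

\textit{Step 4: contradiction.} We have $F=\frac{a+4}2\sin\vartheta+\frac{4-a}4(\sin5\vartheta-\sin3\vartheta)$, whence
$$
\int_0^{\pi/2}F\sin\kappa\vartheta\,d\vartheta=\kappa\cos\frac{\kappa\pi}2\left[-\frac{a+4}{2(\kappa^2-1)}+\frac{4-a}4\Big(\frac1{25-\kappa^2}+\frac1{9-\kappa^2}\Big)\right].
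$$
Here
$$
\frac{a+4}{\kappa^2-1}=\frac b{2(b-1)},\quad4-a=\frac{b^2-4}{b-1},\quad25-\kappa^2=\frac{2(b+2)^2}b,\quad9-\kappa^2=\frac{2(b-2)^2}b.
$$
Thus the square bracket equals $2b/((b-1)(b^2-4))\neq0$. Since $2<\kappa<3$, the cosine is also nonzero. This contradicts Step 3.
\end{proof}

\subsection{Local minimizers in perturbed domains}

We say that a centrally symmetric domain $\Omega$ has a \textit{well at level} $\beta$ if there is an open set $\mathcal O\subset X(\Omega)\setminus\{0\}$, invariant under multiplication by nonzero numbers, such that
$$
\beta=\min_{\mathcal O}R<\inf_{\partial\mathcal O}R,
$$
the boundary being taken in $X(\Omega)\setminus\{0\}$. Then $\beta$ is an eigenvalue of $\Omega$.

\begin{proposition}\label{prop:wells}
Let $p\neq2$ and $n\in\mathbb N$. There is an even $h\in C^\infty(\Sph)$ with the following property. Let $\Omega_\varepsilon$ be obtained from $\Omega_0$ by replacing the unit sphere with $\{|x|=1+\varepsilon h(x/|x|)\}$. Then, for all small $\varepsilon>0$, the domain $\Omega_\varepsilon$ has wells at $n$ distinct levels, and these levels tend to $\mu$ as $\varepsilon\to0$.
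\end{proposition}
\begin{proof}
Let $P_\ell$ be the Gegenbauer polynomials associated with $\Sph$ (the Chebyshev polynomials if $N=2$). By the Funk--Hecke formula,
$$
\int_{\Sph}P_\ell(\omega_N)K(\langle\omega,e\rangle)\,d\omega=\widehat K_\ell\,P_\ell(\langle e,e_N\rangle),
$$
where $\widehat K_\ell$ is a nonzero multiple of the $\ell$-th coefficient of $K$ in this orthogonal basis. By Proposition~\ref{prop:flux}, $\widehat K_\ell\neq0$ for infinitely many even $\ell$. Fix two such indices with $\ell'\geq2$ and $\ell/2-1\geq n\ell'$. The polynomial $P_\ell$ has $\ell$ simple zeros in $(-1,1)$, and hence at least $\ell/2-1$ nondegenerate local minimum points there. On these points $P_{\ell'}$ takes at least $n$ values. So, for small $\tau>0$, the even polynomial $P=P_\ell+\tau P_{\ell'}$ has strict local minimum points $s_1,\dots,s_n\in(-1,1)$ with distinct values $P(s_i)$. Choose a linear combination $h$ of $P_\ell(\omega_N)$ and $P_{\ell'}(\omega_N)$ such that
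\begin{equation}\label{eq:h}
-(p-1)\int_{\Sph}h(\omega)K(\langle\omega,e\rangle)\,d\omega=P(\langle e,e_N\rangle)\quad\text{for all }e\in\Sph.
\end{equation}

Let $V(x)=\chi(|x|)h(x/|x|)x$, where $\chi$ is smooth, vanishes on $[0,3/4]$, and equals $1$ near $1$. The odd diffeomorphism $\mathrm{id}+\varepsilon V$ identifies $X(\Omega_\varepsilon)$ with $X(\Omega_0)$. It transforms the Rayleigh quotient into $R_\varepsilon=R+\varepsilon G+O(\varepsilon^2)R$, where, for $\|u\|_p=1$,
$$
G[u]=\int_{\Omega_0}\Big((|\nabla u|^p-R[u]|u|^p)\dv V-p|\nabla u|^{p-2}\langle DV\,\nabla u,\nabla u\rangle\Big)dx.
$$
The functional $G$ is continuous and $|G|\leq CR$. By the Rellich--Pohozaev identity for $C^1(\overline{\Omega_0})$-solutions \cite{DMS}, $G[u_e]$ equals the left-hand side of \eqref{eq:h}.

Put $M_i=\{u_e:\langle e,e_N\rangle=\pm s_i\}$ and $d_i(u)=\dist_{L^p}(u/\|u\|_p,M_i)$. The map $e\mapsto u_e$ is a homeomorphism onto its image. Hence there are $\rho,c>0$ such that $G[u_e]\geq P(s_i)$ if $d_i(u_e)\leq\rho$, and $G[u_e]\geq P(s_i)+c$ if $d_i(u_e)=\rho$.

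Suppose that $\|v_\varepsilon\|_p=1$ and $R_\varepsilon[v_\varepsilon]\leq\mu+O(\varepsilon)$. Then $R[v_\varepsilon]\to\mu$, and by Lemma~\ref{lem:unique} a subsequence converges strongly in $W_0^{1,p}(\Omega_0)$ to some $u_e$. Along it, $R_\varepsilon[v_\varepsilon]\geq\mu+\varepsilon G[u_e]+o(\varepsilon)$. Using also $M_i$ as test functions, we conclude that
$$
\inf_{d_i\leq\rho}R_\varepsilon=\mu+\varepsilon P(s_i)+o(\varepsilon),\qquad\inf_{d_i=\rho}R_\varepsilon\geq\mu+\varepsilon(P(s_i)+c)+o(\varepsilon).
$$
The first infimum is attained, because the embedding into $L^p$ is compact. So, for small $\varepsilon$, the sets $\{d_i<\rho\}$ are wells at distinct levels.
\end{proof}

\subsection{Attaching a domain with a well}

Let $i$ be the cohomological index of \textsc{Fadell \& Rabinowitz} \cite{FR}. We need three of its properties \cite[Proposition~2.12]{PAO}. It does not decrease under odd continuous maps. It increases by one under suspension. Finally, let $\mathcal A$ be compact and symmetric, and let $f:[0,1]\times\mathcal A\to\R$ be continuous, even in the second variable, negative at $t=0$, and positive at $t=1$. Then $i(f^{-1}(0))\geq i(\mathcal A)$ (the piercing property).

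Denote by $c_k(\Omega)$ the levels \eqref{eq:LS} formed with the index $i$ and sets $\mathcal A\subset X(\Omega)$. They are finite and tend to $+\infty$. The next lemma is a local variant of linking over cones, cf.\ \cite{DL}.

\begin{lemma}\label{lem:attach}
Let $G_1,G_2$ be smooth, bounded, centrally symmetric domains with disjoint closures, and put $G=G_1\cup G_2$. Assume that $G_1$ has a well at a level $\beta\in(c_k(G_2),c_{k+1}(G_2))$, $k\geq1$. Let $\Sigma=[-e_1,e_1]$, and let $D^\delta$ be the open $\delta$-neighborhood of $\overline G\cup\Sigma$. Then for every $\varepsilon>0$ there is $\delta>0$ such that every centrally symmetric domain $\Omega$ with $G\subset\Omega\subset D^\delta$ has an eigenvalue in $[\beta-\varepsilon,\beta+\varepsilon]$.
\end{lemma}
\begin{proof}
Let $\mathcal O$ be the well. We may assume that $\varepsilon<\beta$ and that $\beta+\varepsilon$ is smaller than both $c_{k+1}(G_2)$ and $\inf_{\partial\mathcal O}R$.

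For $u\in X(D^\delta)$, let $\Pi u$ be the unique minimizer of $\|\nabla v\|_p^p+L\|v-u\|_p^p$ over $v\in X(G)$. The map $\Pi$ is continuous, odd, and homogeneous. For fixed $L\geq1$ and small $\delta$, we have
$$
\|\nabla\Pi u\|_p^p+L\|\Pi u-u\|_p^p\leq\|\nabla u\|_p^p+1/L\quad\text{if }\|u\|_p=1,\ R[u]\leq\beta.
$$
Indeed, a sequence of counterexamples with $\delta\to0$ would have a weak limit vanishing a.e.\ outside $\overline G$. This limit belongs to $X(G)$, and using it as a competitor gives a contradiction. Taking $L$ large and then $\delta$ small, we obtain
\begin{equation}\label{eq:Pi}
v\neq0\ \text{ and }\ R[v]<R[u]+\varepsilon\quad\text{for all }v\in[u,\Pi u],\ \text{whenever }R[u]\leq\beta.
\end{equation}

Take $u_*\in\mathcal O$ with $R[u_*]=\beta$, and a compact symmetric $\mathcal C\subset X(G_2)\setminus\{0\}$ with $i(\mathcal C)\geq k$ and $\max_{\mathcal C}R<\beta$. We can normalize $\mathcal C$ in $L^p$. The suspension $\mathcal A=\{su_*+(1-|s|)v:|s|\leq1,\ v\in\mathcal C\}$ satisfies $i(\mathcal A)\geq k+1$ and $\max_{\mathcal A}R=\beta$.

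Suppose that $\Omega$ has no eigenvalue in $[\beta-\varepsilon,\beta]$, and let $\eta_t$ be given by Lemma~\ref{lem:deform} with $Y=X(\Omega)$ and $T=-\mathrm{id}$. Follow first the segment from $u\in\mathcal A$ to $\Pi u$, and then the path $\Pi\eta_t(u)$. By \eqref{eq:Pi}, this defines an odd homotopy $H:[0,1]\times\mathcal A\to X(G)\setminus\{0\}$ with
$$
H(0,\cdot)=\mathrm{id},\qquad R[H]<\beta+\varepsilon,\qquad R[H(1,\cdot)]<\beta.
$$
Write $H=H_1+H_2$ with $H_l\in X(G_l)$, and consider the compact set
$$
Z=\{(t,u):\ \|\nabla H_2\|_p^p\geq(\beta+\varepsilon)\|H_2\|_p^p\}.
$$
On $Z$ we have $H_1\neq0$ and $R[H_1]\leq R[H]$, so $H_1\notin\partial\mathcal O$. Thus $Z$ splits into disjoint compact sets $Z_0$, where $H_1\in\mathcal O$, and $Z_1$, where $H_1\notin\overline{\mathcal O}$. The only points of $Z$ with $t=0$ are $(0,\pm u_*)\in Z_0$. Moreover, $Z_0$ has no points with $t=1$, since $R\geq\beta$ in $\mathcal O$. Apply the piercing property to
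$$
f=\dist(\cdot,Z_0\cup\{t=0\})-\dist(\cdot,Z_1\cup\{t=1\}).
$$
The set $f^{-1}(0)$ has index at least $k+1$ and does not meet $Z$. Its image under $H_2$ is then a compact symmetric subset of $X(G_2)\setminus\{0\}$, of index at least $k+1$, on which $R<\beta+\varepsilon<c_{k+1}(G_2)$. This is impossible.
\end{proof}

\section{Proof and discussion}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Apply Proposition~\ref{prop:wells} to $\Omega_0=B_1$, with $3\mathcal N(\mu+1)+n$ in place of $n$. For small $\varepsilon$, the domain $\Omega_\varepsilon\subset B_2$ is smooth and strictly convex, and it has that many distinct eigenvalues below $\mu+1$. Lemma~\ref{lem:count} gives the claim.

(ii) Now let $\Omega_0$ be the shell. We construct centrally symmetric domains $W_1\subset W_2\subset\dots$ and $D_1\supset D_2\supset\dots$ such that $W_j$ is smooth, $\overline{W_j}\subset D_j\setminus\{0\}$, and $\Sigma\subset D_j$. We start with $W_1=\Omega_0$ and $D_1=B_2$.

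Given $W_j$ and $D_j$, choose $s>0$ such that $\overline{B_{2s}}\subset D_j\setminus\overline{W_j}$ and $c_k(W_j)<s^{-p}\mu<c_{k+1}(W_j)$ for some $k\geq1$. Put $\Lambda=s^{-p}\mu+1$. By Proposition~\ref{prop:wells} and scaling, a perturbed shell $s\Omega_\varepsilon\subset B_{2s}$ has wells at $3\mathcal N(\Lambda)+j$ distinct levels, all lying in $(c_k(W_j),c_{k+1}(W_j))$ and below $\Lambda$. Surround these levels by disjoint closed intervals in $(0,\Lambda)$, and apply Lemma~\ref{lem:attach} to each of them, with $G_1=s\Omega_\varepsilon$ and $G_2=W_j$. Together with Lemma~\ref{lem:count}, this gives $D_{j+1}=D^\delta\subset D_j$ such that
\begin{equation}\label{eq:sandwich}
\begin{gathered}
\text{every centrally symmetric domain $\Omega$ with }W_j\cup s\Omega_\varepsilon\subset\Omega\subset D_{j+1}\\
\text{has at least $j$ non-LS eigenvalues.}
\end{gathered}
\end{equation}
Since $\Sigma$ meets both $W_j$ and $s\Omega_\varepsilon$, and $N\geq2$, the set $D_{j+1}\setminus\{0\}$ is connected. Let $W_{j+1}$ be a smooth centrally symmetric domain which contains $W_j\cup s\Omega_\varepsilon$ and is compactly contained in $D_{j+1}\setminus\{0\}$.

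The bounded domain $\Omega=\bigcup_jW_j$ satisfies the inclusions in \eqref{eq:sandwich} for every $j$, and the proof is complete.
\end{proof}

\begin{remark}
The minimax sequences enter only through Lemma~\ref{lem:count}. So Theorem~\ref{thm:main} also holds for any other index which is bounded above by the genus. The proof of (i) shows that the number of eigenvalues below a fixed level is unbounded in every $C^\infty$-neighborhood of the ball.
\end{remark}

\begin{remark}
Our domains are not the rectangles of \cite{bob1}, and we do not prove that \textit{every} bounded domain has a non-LS eigenvalue when $p\neq2$. Likewise, our answer to \ref{P2} requires $N\geq3$ and $p<2$. We leave open whether the spectrum can fail to be discrete if $N=2$ or $p>2$, and whether it can be uncountable.
\end{remark}

\section{On the spectrum of the ball and other symmetric domains}\label{sec:ball}

In this section we work under the assumptions of Theorem~\ref{thm:acc}. Let $u$ be the positive first eigenfunction of the convex sector $S$, with $\max u=1$. Extended to $\Omega$ by odd reflections, it is an eigenfunction with eigenvalue $\lambda_*$, cf.\ \cite{ADS}. Note that the axis $\{r=0\}$ meets $\Omega$, by convexity and symmetry. Since $N\geq3$, the intersection is an infinite set.

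\begin{lemma}\label{lem:decay}
There is $a>2/(2-p)$ such that $|u|\leq Cr^a$ in $\Omega$.
\end{lemma}
\begin{proof}
By \eqref{eq:m}, we can fix $a>2/(2-p)$ with $(p-1)a^2+(2-p)a<m^2$. For $s\in(1,a]$, choose $k>0$ such that
$$
(p-1)s^2+(2-p)s<k^2<\min\{s^2,m^2\}.
$$
Put $w=r^s\phi(\theta)$, where $\phi=\cos k(\theta-\frac\pi{2m})\geq c$ in $S$. Then $\Delta w=(s^2-k^2)r^{s-2}\phi$, and
$$
\frac{\langle D^2w\nabla w,\nabla w\rangle}{|\nabla w|^2}=r^{s-2}\phi\,\frac{s(s-1)s^2\phi^2+(2s^2-s-k^2)\phi'^2}{s^2\phi^2+\phi'^2}\geq s(s-1)r^{s-2}\phi.
$$
Since $p<2$, it follows that $-\Delta_pw\geq c\,r^{(s-p')(p-1)}$ in $S$, where $p'=p/(p-1)$. If $u\leq Cr^{s_0}$ with $s_0\geq0$, the weak comparison principle in $S$ therefore gives $u\leq Cr^s$ for $s=\min\{a,s_0+p'\}$. Starting from $s_0=0$, we reach $s=a$ in finitely many steps.
\end{proof}

Let $x_0\in S$ be a maximum point of $u$. We parametrize $S$ by $x=x_0+(1-h)(\omega-x_0)$, where $\omega\in\partial S$ and $h\in(0,1]$. Then $dx=(1-h)^{N-1}\,dh\,d\varsigma(\omega)$ for a finite measure $\varsigma$ on $\partial S$. For fixed $\omega$, we speak of a \textit{ray} and write $u(h)$.

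\begin{lemma}\label{lem:rays}
On each ray, $u(h)$ is nondecreasing. There is $\beta\in(0,1]$, independent of the ray, such that
\begin{equation}\label{eq:rays}
\frac h{h'}\leq\Big(\frac{u(h)}{u(h')}\Big)^\beta\quad\text{for }h\leq h',\qquad\text{and in particular}\quad h\leq u(h)^\beta.
\end{equation}
Moreover, $|\nabla u|\geq c\,u^{1-\beta}$ in $S\cap\{u\leq1/2\}$.
\end{lemma}
\begin{proof}
By \textsc{Sakaguchi} \cite{sakaguchi}, the first eigenfunction of a smooth bounded convex domain is log-concave. By approximation from inside, the same holds in $S$. So $f(h)=\log u(h)$ is concave, and it is nondecreasing since it is maximal at $h=1$. By convexity, $\dist(x,\partial S)\geq ch$, and Harnack's inequality gives $f(h)-f(h/2)\leq C$. By concavity, $f'(h)\leq1/(\beta h)$ for some $\beta\in(0,1]$, which implies \eqref{eq:rays}.

If $u(h)\leq1/2$, choose $h'$ with $u(h')=2u(h)$. Then $f'(h)\geq(\log2)/h'\geq c\,u(h)^{-\beta}$, and the gradient bound follows.
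\end{proof}

Put $J(v)=\|\nabla v\|_p^p-\lambda_*\|v\|_p^p$, so that $J(u)=0$ and $J'(u)=0$.

\begin{proposition}\label{prop:negative}
Let $B\subset\Omega\cap\{|u|<1/2\}$ be a ball centered on the axis. There is $\psi\in C_c^\infty(B)$, independent of $\theta$, such that $J(u+t\psi)<0$ for all sufficiently small $t\neq0$.
\end{proposition}
\begin{proof}
Let $\varphi(s,\tau)=(s+\tau)^{p-2}\tau^2$, with $\varphi(0,0)=0$, and note that $\varphi(s,\tau)\leq\min\{s^{p-2}\tau^2,\tau^p\}$. For vectors or scalars $\xi,\eta$, the Taylor remainder $|\xi+\eta|^p-|\xi|^p-p|\xi|^{p-2}\langle\xi,\eta\rangle$ is comparable to $\varphi(|\xi|,|\eta|)$.

With $a$ from Lemma~\ref{lem:decay}, set $q=p+2/a<2$. Fix $\kappa>0$ and then $n\in\mathbb N$ such that
\begin{equation}\label{eq:param}
\kappa\leq\beta,\qquad2\kappa<2-q,\qquad2/n<\kappa\beta(2-p).
\end{equation}
Let $\zeta\in C_c^\infty(B)$ be radial about the center of $B$ and equal to $1$ near it, with $0\leq\zeta\leq1$. Put $\psi=\zeta^n$ and $w=|t|\psi$. For $|t|\leq1$, we have $|\nabla w|\leq Cw^{1-1/n}$. By symmetry,
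$$
J(u+t\psi)\leq C\int_S\varphi(|\nabla u|,|\nabla w|)\,dx-c\,\mathcal G,\qquad\text{where }\ \mathcal G=\int_S\varphi(u,w)\,dx.
$$
The set $S\cap\{\zeta=1,\ r\leq|t|^{1/a}\}$ has measure at least $c|t|^{2/a}$, and $u\leq C|t|$ on it. Hence $\mathcal G\geq c|t|^q$. It remains to show that the first integral is $o(\mathcal G)$ as $t\to0$. We split $S\cap\{w>0\}$ into three regions.

\textit{Region $u\geq w^\kappa$.} By Lemma~\ref{lem:rays}, $|\nabla u|\geq cw^\kappa$. The integrand is at most $Cw^{2-2/n-\kappa(2-p)}\leq C|t|^{2-2\kappa}=o(|t|^q)$.

\textit{Region $w^{1+\kappa}\leq u<w^\kappa$.} Here $u^\beta\leq w^{\kappa\beta}$ and $u^{\beta-1}w\leq w^{\beta-\kappa+\kappa\beta}\leq w^{\kappa\beta}$. By Lemma~\ref{lem:rays} and \eqref{eq:param},
$$
\frac{\varphi(|\nabla u|,|\nabla w|)}{\varphi(u,w)}\leq C\big(u^\beta+u^{\beta-1}w\big)^{2-p}w^{-2/n}\leq C|t|^{\kappa\beta(2-p)-2/n}=o(1).
$$

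\textit{Region $u<w^{1+\kappa}$.} Fix a ray meeting this region, and put $W=w(\omega)$. If a point $x$ of the ray satisfies $u(x)\leq\max\{w(x),W\}$, then \eqref{eq:rays} and $n\beta\geq1$ give $h\leq|t|^\beta\max\{\zeta(x),\zeta(\omega)\}$. Since $\zeta$ is Lipschitz, it follows that
$$
W/2\leq w(x)\leq2W
$$
for all $t$ small enough, independently of the ray. In particular, $W>0$. Define $h_1<h_2\leq1/2$ by $u(h_1)=(2W)^{1+\kappa}$ and $u(h_2)=W$. The part of the ray inside the region lies in $(0,h_1]$, and there the integrand is at most $|\nabla w|^p\leq CW^{p-p/n}$. On $(0,h_2]$, we have $\varphi(u,w)\geq cW^p$. By \eqref{eq:rays}, $h_1/h_2\leq CW^{\kappa\beta}$. Thus the contribution of this ray to the integral over the region is at most $C|t|^{\kappa\beta-p/n}$ times its contribution to $\mathcal G$. The exponent is positive by \eqref{eq:param}, and integration in $\omega$ finishes the proof.
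\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acc}]
Let $Y$ consist of the functions from $\Wo$ that are $2\pi/m$-periodic in $\theta$. Let $T$ be the involution of $Y$ given by
$$
(Tv)(x)=-v(x_1,-x_2,x_3,\dots,x_N).
$$
If $Tv=v\neq0$, then $v$ is odd with respect to all the symmetry hyperplanes. Hence $v|_S\in W_0^{1,p}(S)$ and $R[v]\geq\lambda_*$.

Suppose that, for some $\delta\in(0,\lambda_*)$, there is no eigenvalue in $[\lambda_*-\delta,\lambda_*)$. The set
$$
\mathcal K=\{v\in Y:\ \|v\|_p=1,\ R[v]\leq\lambda_*-\delta\}
$$
is compact in $L^p(\Omega)$, and $v-Tv\neq0$ on it. So there are continuous linear functionals $\ell_1,\dots,\ell_d$ on $L^p(\Omega)$ such that $F(v)=(\ell_i(v-Tv))_{i=1}^d$ does not vanish on $\mathcal K$. Clearly, $F(Tv)=-F(v)$.

Choose $d+1$ disjoint small balls centered on the axis, and let $\psi_1,\dots,\psi_{d+1}\in Y$ be given by Proposition~\ref{prop:negative}. For small $t_0>0$ and $t\in\partial[-t_0,t_0]^{d+1}$, put $v_t=u+\sum_it_i\psi_i$. Since $Tu=u$ and $T\psi_i=-\psi_i$, we have $Tv_t=v_{-t}$. Since the supports are disjoint and $J(u)=0$,
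$$
J(v_t)=\sum_iJ(u+t_i\psi_i)<0.
$$
By compactness, $R[v_t]\leq b$ for all such $t$ and some $b\in(\lambda_*-\delta,\lambda_*)$. Let $\eta_1$ be given by Lemma~\ref{lem:deform} for the interval $[\lambda_*-\delta,b]$. Then
$$
t\mapsto F\big(\eta_1(v_t)/\|\eta_1(v_t)\|_p\big)
$$
is an odd continuous map from $\partial[-t_0,t_0]^{d+1}$ to $\R^d\setminus\{0\}$. This contradicts the Borsuk--Ulam theorem. Thus every interval $[\lambda_*-\delta,\lambda_*)$ contains an eigenvalue.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
For the ball, Theorem~\ref{thm:acc} applies with every large $m$, and $\lambda_*\to+\infty$ as $m\to+\infty$ because $|S|\to0$. For the cube take $m=4$, and for boxes and ellipsoids take $m=2$; then \eqref{eq:m} reduces to the stated bounds on $p$. Finally, each sequence \eqref{eq:LS} has only finitely many terms below $\lambda_*$.
\end{proof}

\begin{remark}
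The eigenvalues \eqref{eq:LS} obey Weyl's law for the cohomological index \cite{mazur} and for the cogenus \cite{bob2}. By Corollary~\ref{cor:ball}, no such law holds for the full spectrum in general: its counting function can be infinite at a finite level.
\end{remark}

\end{document}
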